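\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\sE}{\mathscr E}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}

\title{Interpolation and Brill--Noether existence\\ for general curves in Fano manifolds}
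\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Larson proved that the restricted tangent bundle of a general curve in $\PP^r$ satisfies interpolation. We replace $\PP^r$ by any complex Fano manifold $X$ of Picard number one with stable tangent bundle, and the tangent bundle by any stable bundle $E$ of positive slope. For all but finitely many pairs $(g,d)$ with $g\ge1$ and nonnegative Brill--Noether number, a general curve of genus $g$ has an unobstructed map $f$ of degree $d$ to $X$ such that $f^*E(-D)$ has the fewest possible sections for a general effective divisor $D$ of each degree. Moreover, $f^*E$ is stable if $g\ge2$. This gives the exact numerical threshold for interpolation of $f^*T_X$. For Grassmannians it proves higher rank Brill--Noether existence in the whole expected range, once the genus is large in terms of the rank and the number of sections.
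\end{abstract}

\section{Introduction}

We work over $\CC$. Stability means slope stability. A vector bundle $F$ on a smooth curve \emph{satisfies interpolation} if $H^1(F)=0$ and, for a general effective divisor $D$ of each degree, $H^0(F(-D))=0$ or $H^1(F(-D))=0$.

\subsection{Previous results}

Larson \cite{La} proved that $f^*T_{\PP^r}$ satisfies interpolation for a general nondegenerate map $f$ from a general curve to $\PP^r$. He deduced when a general pointed curve can be mapped through general points, and determined when $f^*T_{\PP^r}(-1)$ satisfies interpolation. The strongest related results that I know are the following.

\begin{itemize}
\item For $\PP^r$, Farkas and Larson \cite{FL} proved that $f^*T_{\PP^r}$ is stable for $g\ge2$, except in genus $2$ and degree $2r$. For $g\ge1$ and degree at least $2r$, they proved that its exterior powers, twisted by general line bundles, have $H^0=0$ or $H^1=0$.
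\item For general Fano hypersurfaces, Ran \cite{Ra} obtained interpolation for the restricted tangent bundle in certain cases where the degree is large compared with the genus. Mioranci \cite{Mi} treated rational curves.
\item For blowups of $\PP^r$ along a linear space, Cela and Lian treated interpolation in genus zero \cite{CL1}, and the existence of nondegenerate unobstructed maps in every genus \cite{CL2}. Lian \cite{Li} proved a sharp existence theorem of the latter kind for quadrics.
\item For Grassmannians, existence is a problem in higher rank Brill--Noether theory. It is known under additional numerical hypotheses; see \cite{Te,CLT} and the survey \cite{Ne}. Feyzbakhsh, Novik and Ortega \cite{FNO} proved Butler's conjecture on the stability of kernel bundles in higher rank for $g\ge8$ and slope greater than $2g-2$.
\end{itemize}

\subsection{The main theorem}

Throughout, $X$ is a Fano manifold of Picard number one and dimension $N\ge2$, and $T=T_X$. The \emph{degree} of a map $f\colon C\to X$ is $d=\deg f^*T$. Let $\Gamma\subset\ZZ$ be the group generated by the degrees of curves in $X$. The \emph{Brill--Noether number} is
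\[
\rho(g,d)=\chi(f^*T)-h^0(X,T)=d-N(g-1)-h^0(X,T).
\]
For $\PP^r$ this is the classical number, with $d$ equal to $r+1$ times the usual degree.

For a vector bundle $E$ on $X$, let $s_m(E)$ be the dimension of the space of sections vanishing at $m$ general points of $X$. Thus $s_0(E)=h^0(X,E)$, and $s_m(E)=0$ for large $m$. Let $C$ be a connected nodal curve, and suppose that $H^0(X,E)\to H^0(C,f^*E)$ is injective. Then every divisor $D$ consisting of $m$ distinct smooth points satisfies
\begin{equation}\label{eq:lower}
h^0(f^*E(-D))\ \ge\ \max\{\chi(f^*E)-m\rk E,\ s_m(E)\}.
\end{equation}

\begin{defi}
The map $f$ is \emph{$E$-minimal} if $H^0(X,E)\to H^0(C,f^*E)$ is injective and, for each $m\ge0$, equality holds in \eqref{eq:lower} for some $D$. If $C$ is smooth, equality then holds for general $D$.
\end{defi}

\begin{thm}\label{thm:main}
Assume that $T$ is stable. Let $\sE$ be a finite set of stable vector bundles of positive slope on $X$, containing $T$. For all but finitely many $(g,d)\in\ZZ_{\ge1}\times\Gamma$ with $\rho(g,d)\ge0$, a general curve $C$ of genus $g$ has a map $f\colon C\to X$ of degree $d$ such that:
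\begin{enumerate}
\item $H^1(f^*T)=0$;
\item $f$ is $E$-minimal for every $E\in\sE$;
\item for every $E\in\sE$, the bundle $f^*E$ is semistable, and it is stable if $g\ge2$.
\end{enumerate}
\end{thm}

In particular, for large $g$ the conclusion holds in \emph{every} degree with $\rho\ge0$, including $\rho=0$. The tangent bundle is stable for every K\"ahler--Einstein Fano manifold of Picard number one, hence for all rational homogeneous spaces of Picard number one. It is also stable for all smooth Fano complete intersections of dimension at least three \cite{PW}.

Call $f$ \emph{unobstructed} if $H^1(f^*T)=0$, and \emph{nondegenerate} if no nonzero vector field on $X$ vanishes along its image. For $\PP^r$ this is the usual nondegeneracy. Put
\[
c_m=mN-s_0(T)+s_m(T),\qquad c(X)=\max\bigl(\{0\}\cup\{c_m:s_m(T)>0\}\bigr).
\]
The number $c_m$ is the codimension of a general $\Aut X$-orbit in $X^m$.

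\begin{cor}\label{cor:interp}
Assume that $T$ is stable. The following hold for all but finitely many $(g,d)\in\ZZ_{\ge1}\times\Gamma$.
\begin{enumerate}
\item A general curve of genus $g$ has a nondegenerate map $f$ of degree $d$ to $X$ such that $f^*T$ satisfies interpolation if and only if $\rho(g,d)\ge c(X)$.
\item For any $m\ge0$, let $(C,p_1,\dots,p_m)$ be a general pointed curve of genus $g$, and let $q_1,\dots,q_m\in X$ be general. There is a nondegenerate unobstructed map of degree $d$ with $f(p_i)=q_i$ for all $i$ if and only if $\rho(g,d)\ge c_m$.
\end{enumerate}
The threshold takes the following values:
\[
c(X)=\begin{cases}
0&\text{if $H^0(X,T)=0$, or $X$ is a Grassmannian $G(a,n)$ with $n\ne2a$},\\
a&\text{if $X=G(a,2a)$ with $a\ge2$},\\
N(N-3)/2&\text{if $X$ is a quadric of dimension $N\ge3$}.
\end{cases}
\]
\end{cor}

\begin{cor}\label{cor:BN}
Fix $n>a\ge2$. For all but finitely many pairs $(g,e)$ with $g\ge2$ and
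\[
a^2(g-1)+1-n\bigl(n-e+a(g-1)\bigr)\ge0,
\]
a general curve $C$ of genus $g$ carries a stable bundle $F$ of rank $a$ and degree $e$, and an $n$-dimensional subspace $V\subset H^0(F)$, with these properties: the map $V\otimes\OO_C\to F$ is surjective with stable kernel, and the Petri map $V\otimes H^0(F^\vee\otimes\omega_C)\to H^0(\End F\otimes\omega_C)$ is injective.
\end{cor}

The proof also gives a restriction theorem for rational curves. It does not require $T$ to be stable.

\begin{thm}\label{thm:balanced}
Given finitely many stable bundles $E$ on $X$, there is a very free map $u\colon\PP^1\to X$ such that each $u^*E$ is a direct sum of line bundles of equal degree.
\end{thm}

The new features of Theorem~\ref{thm:main} are that the target and the bundle are arbitrary, subject to the stated hypotheses, and that the whole range $\rho\ge0$ is covered up to a finite set. To my knowledge it is new even for $\PP^r$, where it applies to every stable bundle of positive slope.

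I do not determine the finite exceptional set. For $X=\PP^r$ and $\sE=\{T\}$, Larson's theorem shows that (1) and (2) have no exceptions. For other targets exceptions do occur, and genus zero has to be excluded (Remark~\ref{rem:sharp}). The theorem concerns one component of the space of maps. In particular, Corollary~\ref{cor:BN} gives the conclusion of Butler's conjecture on one component of the space of coherent systems.

\subsection{Method and conventions}

Larson attaches rational normal curves, on which the tangent bundle is a sum of line bundles of equal degree. Farkas and Larson start such an induction from an elliptic curve. I use both ideas. Section~\ref{sec:hol} constructs the necessary curves on $X$ using holonomy, whose role for stable bundles was studied in \cite{BK}.

Attaching these curves is enough only when $\rho$ is large. The main new step is a way to lower $\rho$. We regard the sections of $f^*E$ that do not come from $X$ as a lift of $C$ to a vector bundle over $X$. Section~\ref{sec:density} shows that attachments which do not change cohomology can make this lift pass through general points of the total space. Identifying pairs of such points then imposes general linear conditions on the sections.

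We use standard facts on rational curves from \cite{Ko96}. The manifold $X$ is rationally connected and simply connected. A map $u\colon\PP^1\to X$ is \emph{free} if $u^*T$ is nef, and \emph{very free} if $u^*T$ is ample. A general deformation of a free map avoids any given closed subset of codimension at least two.

If $C$ is nodal and $H^1(f^*T)=0$, the space of maps is smooth at $f$ over a versal deformation of $C$. Hence $f$ deforms to a map from a general smooth curve. If $H^1(f^*T(-p_1-\dots-p_m))=0$, evaluation at the points $p_i$ is smooth at $f$.

\section{Holonomy and balanced rational curves}\label{sec:hol}

Until Proposition~\ref{prop:M}, $\sE$ is any finite set of stable bundles on $X$.

Fix a K\"ahler form $\omega$. Each $E\in\sE$ has a Hermite--Einstein metric \cite{UY}. The projectivized unitary frame bundles together form a principal $\prod_E PU(\rk E)$-bundle with connection. Let $K$ be its holonomy group. It is connected because $X$ is simply connected.

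The Lie algebra $\mathfrak k\subset\bigoplus_E\mathfrak{su}(\rk E)$ acts irreducibly on each $\CC^{\rk E}$. Otherwise $E$ would be a direct sum of two parallel, hence holomorphic, subbundles. By Schur's lemma $\mathfrak k$ has trivial center. So $\mathfrak k$ is semisimple and $K$ is compact.

Let $G$ be the complexification of $K$. The curvature $\Theta$ has type $(1,1)$, so the holonomy reduction defines a holomorphic, hence algebraic, principal $G$-bundle $P$. Each $\PP(E)$ is associated with $P$. Consider the Atiyah sequence
\begin{equation}\label{eq:atiyah}
0\to\ad P\to\cA\to T\to0.
\end{equation}
Up to a nonzero constant, its class in $H^1(\Omega^1_X\otimes\ad P)$ is represented by $\Theta$.

\begin{lem}\label{lem:slope}
Every nonzero torsion-free quotient of $\cA$ has positive slope.
\end{lem}

\begin{proof}
The bundle $\ad P$ is a parallel subbundle of $\bigoplus_E\End E$, so it is Hermite--Einstein with constant zero. It is therefore a direct sum of parallel subbundles $V_i$ that are stable of slope zero, and every holomorphic map $\ad P\to V_i$ is parallel \cite{Kob}.

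The Hermite--Einstein equation gives $\Lambda_\omega\Theta=0$. The Bianchi identity gives $\bar\partial\Theta=0$ and $D'\Theta=0$, where $D'$ is the $(1,0)$-part of the connection. By the K\"ahler identities, $\bar\partial^*\Theta=0$. Thus $\Theta$ is harmonic.

If the lemma fails, there is a nonzero map $\lambda\colon\cA\to Q$ with $Q$ stable and reflexive of slope at most zero. Every nonzero torsion-free quotient of $T$ has positive slope, as one sees on a general very free curve. So $\lambda$ does not factor through $T$, and it is nonzero on some $V_i$. By stability and reflexivity, $V_i\to Q$ is an isomorphism. We identify $Q$ with $V_i$.

The restriction $\lambda_0\colon\ad P\to V_i$ is parallel, so $\lambda_0(\Theta)$ is harmonic. Since $\lambda_0$ extends to $\cA$, the form $\lambda_0(\Theta)$ is also $\bar\partial$-exact. Hence it vanishes. The curvature thus takes values in the proper parallel subbundle $\ker\lambda_0$. This contradicts the Ambrose--Singer theorem, by which the parallel transports of the values of the curvature span $\mathfrak k$.
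\end{proof}

Call $u\colon\PP^1\to X$ \emph{positive} if $u^*\cA$ is ample. A positive map is very free.

\begin{lem}\label{lem:positive}
Positive maps exist.
\end{lem}

\begin{proof}
We use the Grauert--M\"ulich argument for free curves, as in \cite{LRT}.

By \cite[Theorem 6]{Ko03}, there is a family $\Phi\colon W\times\PP^1\to X$ of very free maps, with $W$ smooth and irreducible, such that $\pi_1(\Phi^{-1}X^\circ)\to\pi_1(X^\circ)$ is surjective for every dense open $X^\circ\subset X$. Here $\pi_1$ is the algebraic fundamental group. By Stein factorization, $\CC(X)$ is algebraically closed in $\CC(W\times\PP^1)$.

Put $n=\rk\cA$. Let $H$ be the component of the smooth scheme of very free maps that contains the maps
\[
u_{w,t}(s)=\Phi(w,t+s^{n^2}),\qquad (w,t)\in W\times\mathbb A^1.
\]
The evaluation map $\ev\colon H\times\PP^1\to X$ is smooth, and $(w,t)\mapsto(u_{w,t},0)$ is a morphism over $X$. By normality, the algebraic closure of $\CC(X)$ in $\CC(H\times\PP^1)$ consists of regular functions on the generic fiber of $\ev$. It therefore embeds in $\CC(W\times\mathbb A^1)$, and so equals $\CC(X)$. Hence the general fiber of $\ev$ is irreducible.

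For general $u\in H$, write $u^*\cA=\bigoplus\OO(a_i)$ with $a_1\ge\dots\ge a_n$. Let $b$ be the largest index with $a_b-a_{b+1}\ge2$, and put $b=0$ if there is none. Over a dense open subset of $H$, the first $b$ summands form a subbundle $\cF\subset\ev^*\cA$.

On $\{u\}\times\PP^1$, the relative tangent bundle of $\ev$ is an extension of $T_{\PP^1}$ by the kernel of $H^0(u^*T)\otimes\OO\to u^*T$. This kernel is a sum of copies of $\OO(-1)$. On the same curve, all summands of $\cF^\vee\otimes(\ev^*\cA/\cF)$ have degree at most $-2$. So the map to the Grassmann bundle of $\cA$ defined by $\cF$ has zero derivative along the fibers of $\ev$.

Since the general fiber is irreducible, $\cF$ is generically the pullback of a saturated subsheaf of $\cA$. Let $Q$ be the quotient by that subsheaf. A general $u$ avoids the locus where $Q$ is not locally free. The class of $u$ is $n^2$ times the class of a curve, so Lemma~\ref{lem:slope} gives
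\[
a_{b+1}+\dots+a_n=\deg u^*Q\ge n^2.
\]
If $a_n\le0$, every term on the left is at most $n-1$. This is impossible, so $a_n>0$.
\end{proof}

\begin{lem}\label{lem:degrees}
Every sufficiently large element of $\Gamma$ is the degree of a positive map.
\end{lem}

\begin{proof}
Let $S$ be the set of degrees of positive maps. Let $u$ be positive and $v$ free, and suppose that for some integer $b$,
\[
H^1(v^*\cA(b))=0,\qquad H^1(u^*\cA(-3-b))=0.
\]
Deform $u$ and $v$ to pass through the same general point, and glue them there. The resulting map $f$ is unobstructed. If $L$ has degree $b$ on the source of $v$ and degree $-2-b$ on the source of $u$, then $H^1(f^*\cA\otimes L)=0$. Since $L$ has total degree $-2$, a general smoothing of $f$ is positive.

If $v$ is also positive, we can take $b=-1$. So $S$ is closed under addition. For arbitrary free $v$, we can take $b$ large and then replace $u$ by a cover of large degree. So the group generated by $S$ contains the degree of every free rational curve.

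Any rational curve can be smoothed to a free one after attaching suitable very free curves \cite[II.7, IV.3.9]{Ko96}. On a rationally connected manifold, rational curves generate the Chow group of one-cycles \cite[Theorem 1.3]{TZ}. Therefore $S$ generates $\Gamma$. A semigroup of positive integers contains all large elements of the group that it generates.
\end{proof}

\begin{lem}\label{lem:versal}
Let $C$ be a smooth curve of genus $g$, and let $f\colon C\to X$ satisfy $H^1(f^*\cA)=0$. Let $f'\colon C\to X$ be a general deformation of $f$.
\begin{enumerate}
\item If $g=0$ and $f^*P$ is topologically trivial, then $f'^*P$ is trivial.
\item If $g\ge1$, then $f'^*E$ is semistable for every $E\in\sE$. It is stable if $g\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
The stack $\Bun_G(C)$ is smooth. Its connected components correspond to topological types, which are indexed by $\pi_1(G)=\pi_1(K)$; see \cite{Ram,Ho}. By \eqref{eq:atiyah}, $\Mor(C,X)$ is smooth at $f$, and the map $H^0(f^*T)\to H^1(f^*\ad P)$ is surjective. This map is the differential of $\Mor(C,X)\to\Bun_G(C)$, so that morphism is smooth at $f$.

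The required properties are open in $\Bun_G(C)$. It thus suffices to find one $G$-bundle of the given topological type that has them. In (1), take the trivial bundle, which is rigid.

For (2), let $\widetilde K$ be the universal cover of $K$ and let $z\in\ker(\widetilde K\to K)$. A solution of $\prod_{i=1}^g[A_i,B_i]=z$ in $\widetilde K$ defines a flat $K$-bundle of the topological type corresponding to $z$. Every element of $\widetilde K$ is a commutator \cite{Go}, so solutions exist. For $g\ge2$ we can also choose $A_1,B_1$ to generate a dense subgroup \cite{Ku}.

The associated projective bundles are flat and unitary, and for $g\ge2$ they have irreducible monodromy. A vector bundle with such a projectivization is polystable, and it is stable when the monodromy is irreducible \cite{NS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
Precompose a positive map with a self-map of $\PP^1$ of degree $|\pi_1(G)|$. The result is positive, and the pullback of $P$ is topologically trivial. By Lemma~\ref{lem:versal}, a general deformation $u$ has $u^*P$ trivial. Then each $\PP(u^*E)$ is trivial. Note that $u$ is still positive.
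\end{proof}

From now on, $X$ and $\sE$ are as in Theorem~\ref{thm:main}, and the members of $\sE$ are pairwise nonisomorphic. We fix the usual trivializations of the bundles $\OO(i)$ on $\mathbb A^1\subset\PP^1$.

\begin{prop}\label{prop:M}
There are a nonempty smooth irreducible open subset $M\subset\Mor(\PP^1,X)$ and integers $l(E)\ge1$, with $k:=l(T)\ge2N$, such that every $u\in M$ satisfies:
\begin{enumerate}
\item[\rm(M1)] $u$ is positive;
\item[\rm(M2)] $u^*E\cong\OO(l(E))^{\oplus\rk E}$ for every $E\in\sE$;
\item[\rm(M3)] under an identification $u^*T=\OO(k)\otimes\CC^N$, the derivatives $u'(t)$, for $t\in\mathbb A^1$, span $\CC^N$.
\end{enumerate}
\end{prop}

\begin{proof}
The conditions are open, and we have just constructed a map satisfying (M1) and (M2). Precompose it with a polynomial of large degree that has $N$ distinct critical points $t_1,\dots,t_N\in\mathbb A^1$. The result $u$ satisfies (M1) and (M2), with $k\ge2N$ and $u'(t_i)=0$.

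Let $v_1,\dots,v_N$ be a basis of $\CC^N$. Choose $\eta\in H^0(u^*T)$ with $\eta(t_i)=0$ and $\eta'(t_i)=v_i$. Let $u_\epsilon$ be a deformation of $u$ with tangent vector $\eta$. The identification in (M3) extends holomorphically in $\epsilon$, and $u_\epsilon'(t_i)=\epsilon v_i+O(\epsilon^2)$. So $u_\epsilon$ satisfies (M3) for small $\epsilon\ne0$.
\end{proof}

For $j\le k$ and distinct $t_0,\dots,t_j\in\PP^1$, evaluation $M\to X^{j+1}$ at these points is smooth. It is \'etale for $j=k$. In particular, the set
\[
\Xi=\{(u(t_0),\dots,u(t_k)):u\in M,\ t_i\text{ distinct}\}
\]
is open and dense in $X^{k+1}$.

\section{Attaching rational curves}

The members of $M$ have degree $\delta=kN$. For every integer $j$, put
\[
e_j(g,d)=\frac{jd}{\delta}-g+1.
\]
Since $X$ has Picard number one, a map $f$ of degree $d$ from a curve of arithmetic genus $g$ satisfies
\[
\chi(f^*E)=e_{l(E)}\rk E,\qquad \rho=Ne_k-h^0(X,T).
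\]
Fix $m_0\ge k+1$ such that $s_{m_0}(E)=0$ for all $E\in\sE$, and put $A=m_0+\max_E h^0(X,E)$. The right side of \eqref{eq:lower} equals $\max\{\chi(f^*E)-m\rk E,0\}$ when $e_{l(E)}\ge A$. It equals $s_m(E)$ when $e_{l(E)}\le0$.

\begin{defi}
Let $C$ be a connected nodal curve of arithmetic genus $g\ge1$ with smooth components. A map $f\colon C\to X$ is \emph{good} if:
\begin{enumerate}
\item[(G1)] $H^1(f^*T)=0$;
\item[(G2)] $f$ is $E$-minimal for every $E\in\sE$;
\item[(G3)] each $f^*E$ is semistable on every component and, if $g\ge2$, stable on some component;
\item[(G4)] $f(C)^{k+1}$ meets $\Xi$.
\end{enumerate}
A pair $(g,d)$ is \emph{good} if there is a good map of genus $g$ and degree $d$.
\end{defi}

\begin{lem}\label{lem:smooth}
If $f$ satisfies (G1), it deforms to a map from a general smooth curve. Each of (G1)--(G4) that holds for $f$ also holds for a general deformation.
\end{lem}

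\begin{proof}
The first assertion was recalled in the introduction. Conditions (G1) and (G4) are open. In (G2) only finitely many $m$ matter, since the vanishing of $H^0$ persists when $D$ is enlarged. So (G2) is open by semicontinuity and \eqref{eq:lower}.

A bundle that is semistable on every component of a nodal curve is semistable on a general smoothing. If it is also stable on one component, it is stable on a general smoothing. See \cite[Proposition 2.3 and Lemma 4.1]{CLV} or \cite[\S2.2]{FL}. This gives (G3).
\end{proof}

It therefore suffices to prove that all but finitely many of the pairs in Theorem~\ref{thm:main} are good.

Let $u\in M$, let $t_0,\dots,t_j\in\PP^1$ be distinct, and let $p_i\in C$ satisfy $f(p_i)=u(t_i)$. To \emph{attach $u$ at $j+1$ points} is to glue each $t_i$ to $p_i$. If some $p_i$ are nodes or coincide, we first insert rational components on which the map is constant, so that the $p_i$ become distinct smooth points. Such insertions change neither the genus nor the cohomology of pulled-back bundles, and they preserve (G1)--(G4). We make them whenever needed.

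An attachment at $j+1$ points adds $(j,\delta)$ to $(g,d)$. So it adds $i-j$ to $e_i$.

\begin{lem}\label{lem:attach}
Let $E\in\sE$ and $l=l(E)$. Suppose that $f\colon C\to X$ is $E$-minimal, and let $f'\colon C'\to X$ be obtained by attaching a member of $M$ at $j+1$ points. Then $f'$ is $E$-minimal in each of the following cases:
\[
\text{\rm(a) }j=l;\qquad
\text{\rm(b) }j<l\text{ and }e_l(g,d)\ge A;\qquad
\text{\rm(c) }j>l\text{ and }e_l(g,d)\le0.
\]
In case (a), restriction $H^0(f'^*E)\to H^0(f^*E)$ is an isomorphism.
\end{lem}

\begin{proof}
Injectivity on $H^0(X,E)$ is preserved. Put $r=\rk E$. Let $D'$ consist of a divisor $D$ on $C$ and $b$ points on the new component, all away from the nodes. There is an exact sequence
\[
0\to\OO_{\PP^1}(l-j-1-b)^{\oplus r}\to f'^*E(-D')\to f^*E(-D)\to0.
\]
By semicontinuity, we can choose $D$ of any degree, away from the new nodes, so that equality holds in \eqref{eq:lower} for $f$. Let $m=\deg D'$.

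In (a), take $b=0$. The left term has no cohomology, and $\chi$ is unchanged.

In (c), take $b=0$. Then $h^0(f'^*E(-D'))\le h^0(f^*E(-D))=s_m(E)$.

In (b), if $m\ge l-j$, take $b=l-j$. The left term has no cohomology, so $h^0(f'^*E(-D'))=\max\{\chi(f'^*E)-mr,0\}$. If $m<l-j$, take $b=m$ and $D=0$. Since $H^1(f^*E)=0$, we get $H^1(f'^*E(-D'))=0$.

In every case the lower bound \eqref{eq:lower} for $f'$ is attained.
\end{proof}

\begin{prop}\label{prop:fixed}
For fixed $g\ge1$, the pair $(g,d)$ is good for all sufficiently large $d\in\Gamma$.
\end{prop}

\begin{proof}
Put $d_0=d-(g-1)\delta$. By Lemma~\ref{lem:degrees}, there are two positive maps whose degrees sum to $d_0$. Deform them to pass through the same two general points, and glue them there. The pullback of $\cA$ to this curve of genus one has $H^1=0$. Smooth the map and apply Lemma~\ref{lem:versal}. We obtain a smooth genus one curve $C_0$ and a map $f_0$ of degree $d_0$, such that $H^1(f_0^*\cA)=0$ and all $f_0^*E$ are semistable.

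For large $d_0$, the slope of $f_0^*T$ exceeds $m_0$. Evaluation at $m_0$ distinct points of $C_0$ is then smooth at $f_0$. After a deformation, $f_0$ passes through $m_0$ general points of $X$. This gives (G4), and it makes each map $H^0(X,E)\to H^0(f_0^*E)$ injective.

A semistable bundle $F$ of nonzero degree on $C_0$ has $h^0(F)=\max\{\deg F,0\}$. If $\deg F=0$, then $H^0(F\otimes L)=0$ for all but finitely many line bundles $L$ of degree zero. Now $f_0^*E$ has positive degree, and a general effective divisor of positive degree on $C_0$ defines a general line bundle. So $f_0^*E$ satisfies interpolation. Hence $f_0$ is good, which settles $g=1$.

For $g\ge2$, use (G4) to attach $g-1$ members of $M$, each at two points. If $d_0\ge A\delta$, Lemma~\ref{lem:attach}(a),(b) shows that (G2) is preserved. By (M1), the pullback of $\cA$ still has $H^1=0$. Smooth the map and apply Lemma~\ref{lem:versal} again to obtain (G3).
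\end{proof}

\section{A density theorem}\label{sec:density}

Fix a good map $f\colon C\to X$ with $C$ smooth, and an integer $j$ with $1\le j\le k$. Let $E_1,\dots,E_s$ be the members of $\sE$ with $l(E_i)=j$. There may be none. Choose complements
\[
H^0(C,f^*E_i)=H^0(X,E_i)\oplus U_i.
\]
Let $\pi\colon\VV\to X$ be the total space of the bundle $V=\bigoplus_i E_i\otimes U_i^\vee$. A point of $\VV$ is a point $x\in X$ together with linear maps $\phi_i\colon U_i\to E_i|_x$. Evaluation of sections defines a lift $\tau\colon C\to\VV$ of $f$.

A \emph{lifted curve} is a map $\sigma\colon\PP^1\to\VV$ with $\pi\sigma\in M$. For $u\in M$, the bundle $u^*V$ is a sum of copies of $\OO(j)$. So there is a unique lift of $u$ with prescribed values at $j+1$ distinct points, and it depends algebraically on these data.

Call a subset $Z\subset\VV$ \emph{invariant} if it contains the image of every lifted curve $\sigma$ for which $\sigma^{-1}(Z)$ has at least $j+1$ points. Let $\Sigma$ be the smallest invariant subset containing $\tau(C)$.

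\begin{prop}\label{prop:density}
The set $\Sigma$ contains a dense Zariski open subset of $\VV$.
\end{prop}

\begin{proof}
Consider the irreducible closed subsets $Z\supset\tau(C)$ of $\VV$ such that $\Sigma$ contains a dense open subset of $Z$. The set $\tau(C)$ is one of them. Choose one of maximal dimension. We prove that $Z=\VV$.

\medskip\noindent\emph{Step 1: $Z$ is invariant.}
Let $I$ parametrize tuples $(u,t_0,\dots,t_j,z_0,\dots,z_j)$ with $u\in M$, the $t_a$ distinct, and $z_a\in Z\cap\pi^{-1}(u(t_a))$. The map $I\to Z^{j+1}$ is smooth, since it is a base change of a smooth evaluation map. So every irreducible component $I'$ of $I$ dominates $Z^{j+1}$.

The lifts with $\sigma(t_a)=z_a$ define a morphism $I'\times\PP^1\to\VV$. The closure $Z'$ of its image is irreducible and contains $Z$. On a dense open subset of $I'$, all $z_a$ lie in $\Sigma$, and so the whole lifted curve lies in $\Sigma$. By Chevalley's theorem, $\Sigma$ contains a dense open subset of $Z'$. Maximality gives $Z'=Z$. As this holds for every $I'$, the set $Z$ is invariant.

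\medskip\noindent\emph{Step 2: $Z$ dominates $X$.}
By Step 1, a member of $M$ that sends $j+1$ distinct points into $\pi(Z)$ has its whole image in $\pi(Z)$. By (G4) there is such a member $u$. By (M3), we can choose distinct $t_0,\dots,t_k\in\mathbb A^1$ so that the vectors $u'(t_a)$ span $\CC^N$.

Evaluation at these points is \'etale on $M$. So for $y=(y_0,\dots,y_k)$ near $(t_0,\dots,t_k)$, there is a holomorphic family $u_y\in M$ deforming $u$, with $u_y(t_a)=u(y_a)$. Each $u_y$ has image in $\pi(Z)$.

Let $L_0,\dots,L_k$ be the Lagrange polynomials for $t_0,\dots,t_k$. At $y=(t_0,\dots,t_k)$ we have
\[
\frac{\partial u_y(t)}{\partial y_a}=L_a(t)\,u'(t_a)\in\CC^N,
\]
because both sides are sections of $\OO(k)\otimes\CC^N$ with the same values at $t_0,\dots,t_k$. For any other $t\in\mathbb A^1$, these vectors span $\CC^N$. So $\pi(Z)$ contains a nonempty Euclidean open subset of $X$.

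\medskip\noindent\emph{Step 3: the general fiber of $Z\to X$ is an affine subspace.}
Choose a dense open $X^\circ\subset X$ over which the fibers of $Z$ have the same pure dimension $h$ and the same number $\nu\ge1$ of irreducible components. Let $u\in M$ meet $X^\circ$, and write $u^*V=\OO(j)\otimes W$. For $t\in J:=\mathbb A^1\cap u^{-1}(X^\circ)$, let $Z_t\subset W$ be the fiber of $Z$ over $u(t)$.

For distinct $t_0,\dots,t_j,t\in J$, invariance gives
\begin{equation}\label{eq:sum}
L_0(t)Z_{t_0}+\dots+L_j(t)Z_{t_j}\subset Z_t.
\end{equation}
Here the $L_a$ are the Lagrange polynomials for $t_0,\dots,t_j$, so all $L_a(t)$ are nonzero. Since $j\ge1$, a translate of $L_0(t)Z_{t_0}+L_1(t)Z_{t_1}$ lies in $Z_t$.

Let $Y_0$ and $Y_1$ be irreducible components of $L_0(t)Z_{t_0}$ and $L_1(t)Z_{t_1}$. The closure of $Y_0+Y_1$ is irreducible of dimension at most $h$. It therefore equals $Y_0+y$ for every $y\in Y_1$. Consequently $Y_1-Y_1$ lies in the group
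\[
W_0=\{w\in W:Y_0+w=Y_0\}.
\]
This is a Zariski closed subgroup of $W$, hence a linear subspace, and $\dim W_0\le\dim Y_0=h$. Since $\dim Y_1=h$, both $Y_0$ and $Y_1$ are cosets of $W_0$. The distinct points $t_0,t_1$ and the two components were arbitrary. So all components of all $Z_t$, for $t\in J$, are cosets of one subspace $W_0$.

Modulo $W_0$, each $Z_t$ is a set of $\nu$ points. The sum of two $\nu$-element subsets of a complex vector space has at least $2\nu-1$ elements, as one sees by ordering them with a general real linear functional. By \eqref{eq:sum}, $2\nu-1\le\nu$. Hence $\nu=1$.

\medskip\noindent\emph{Step 4: $Z=\VV$.}
By Step 3, $Z$ is an affine subbundle of $V$ over a dense open subset of $X$. Its bundle of directions extends to a saturated subsheaf $\cF\subset V$. A general $u\in M$ avoids the locus where $\cF$ is not a subbundle, and Step 3 gives $u^*\cF=\OO(j)\otimes W_0$.

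Suppose that $\cF\ne V$. Since $X$ has Picard number one, the bundles $E_i$ and the sheaf $V/\cF$ all have the same slope. As $V$ is semistable, so is $V/\cF$. Take a stable torsion-free quotient of $V/\cF$ of the same slope. Its reflexive hull receives a nonzero map from some $E_i$, so it is isomorphic to $E_i$. We obtain a nonzero map $V\to E_i$ that kills $\cF$. By stability, $\Hom(V,E_i)=U_i$. So this map is the evaluation $\ev_\xi$ at some nonzero $\xi\in U_i$.

The map $\ev_\xi$ is constant on the general fiber of $Z\to X$. It therefore defines a rational section $v$ of $E_i$. A general $u\in M$ has a lift $\sigma$ contained in $Z$, by Steps 1 and 2. Thus $u^*v=\ev_\xi\circ\sigma$ is regular on $\PP^1$.

Suppose that $v$ has a nonzero polar divisor $Y$. As a section of $E_i(Y)$, it is nonzero at the generic point of each component of $Y$. A general $u\in M$ avoids the points of $Y$ where this section vanishes, since they have codimension at least two in $X$. Such a $u$ is not contained in $Y$, and it meets $Y$ because $Y$ is ample. Then $u^*v$ has a pole, a contradiction. So $v\in H^0(X,E_i)$.

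The equation $\ev_\xi=v\circ\pi$ holds on a dense subset of $Z$, hence on all of $Z$. Restricting it to $\tau(C)$ gives $\xi=f^*v$. This contradicts $U_i\cap H^0(X,E_i)=0$. Therefore $\cF=V$ and $Z=\VV$.
\end{proof}

\section{Proof of the main theorem}

Say that $(g,d)$ is \emph{$j$-adapted} if $g\ge2$, $e_{j-1}(g,d)\le0$ and $e_{j+1}(g,d)\ge A$. In that case $e_i\le0$ for all $i<j$, and $e_i\ge A$ for all $i>j$.

\begin{lem}\label{lem:move}
Let $0\le j\le k$. If $(g,d)$ is good and $j$-adapted, then so is $(g+j,d+\delta)$.
\end{lem}

\begin{proof}
Use (G4) to attach a member of $M$ at $j+1$ points. Condition (G1) is preserved because $j\le k$. Condition (G2) is preserved by Lemma~\ref{lem:attach}. Conditions (G3) and (G4) are clear. Finally, $e_{j-1}$ decreases and $e_{j+1}$ increases.
\end{proof}

This operation leaves $e_j$ unchanged. The next one lowers $e_j$ by any prescribed integer.

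\begin{prop}\label{prop:lower}
Let $1\le j\le k$, let $(g,d)$ be good and $j$-adapted, and let $c\ge0$ be an integer. If $j=k$, assume that $\rho(g,d)\ge cN$. Then $(g+qj+c,\ d+q\delta)$ is good for all sufficiently large $q$.
\end{prop}

\begin{proof}
Choose a good map $f\colon C\to X$ of genus $g$ and degree $d$, with $C$ smooth. We use the notation of Section~\ref{sec:density}.

\medskip\noindent\emph{Extensions.}
An \emph{extension} is a map $f'\colon C'\to X$ obtained from $f$ by successively attaching members of $M$, each at $j+1$ points. By Lemma~\ref{lem:attach}(a),
\[
H^0(C',f'^*E_i)=H^0(X,E_i)\oplus U_i.
\]
So $\tau$ extends uniquely to a lift $\tau'\colon C'\to\VV$. At a point with image $(x,\phi)\in\VV$, the section $(v,\xi)$ takes the value $v(x)+\phi_i(\xi)$.

On each attached component, $\tau'$ is the lifted curve determined by its values at the attaching points. The same lifted curve can be attached to any other extension whose image in $\VV$ contains those values. So, given two extensions, we can repeat the attachments of the second on the first. This gives an extension containing all the lifted curves of both.

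It follows that the union of the images of all extensions is invariant, and hence contains $\Sigma$. It also follows that any finite subset of $\Sigma\setminus\tau(C)$ lies on the attached lifted curves of a single extension.

\medskip\noindent\emph{Construction.}
Fix an integer $m_1\ge\max\{m_0,e_j(g,d)\}$. Choose a general point of the irreducible variety $(\VV\times_X\VV)^c\times\VV^{m_1}$. Write its coordinates as
\[
z_a=(x_a,\phi_a),\quad z'_a=(x_a,\phi'_a)\quad(1\le a\le c),\qquad w_b=(y_b,\psi_b)\quad(1\le b\le m_1).
\]
By Proposition~\ref{prop:density}, and since $\dim\VV\ge2$, all these points lie in $\Sigma\setminus\tau(C)$. Choose an extension $C'$ whose attached lifted curves pass through them. Let $R_a\subset C'$ be an attached component with a point $t_a$ that maps to $z'_a$.

For each $a$, take a new copy $R'_a$ of $R_a$, with the same map to $X$. Glue $j+1$ general points of $R'_a$ to the corresponding points of $R_a$. This is again an extension, and the lifts of $R'_a$ and $R_a$ agree. Now also glue $t_a\in R'_a$ to a point of $C'$ that maps to $z_a$. This is possible because both points map to $x_a\in X$. Call the result $f''\colon C''\to X$.

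Altogether we have attached $q_0\ge c$ members of $M$. Of these, $c$ were attached at $j+2$ points and the others at $j+1$ points. So $f''$ has genus $g+q_0j+c$ and degree $d+q_0\delta$. None of these attachments increases $e_{j-1}$ or decreases $e_{j+1}$. Hence every intermediate pair, and the final one, is $j$-adapted. By Lemma~\ref{lem:attach}, $f''$ is $E$-minimal whenever $l(E)\ne j$.

\medskip\noindent\emph{The bundles with $l(E)=j$.}
Let $E=E_i$, and drop the index $i$. Put $r=\rk E$, $s_m=s_m(E)$ and $\chi''=\chi(f''^*E)=\chi(f^*E)-cr$. The last $c$ gluings give
\[
H^0(f''^*E)=H^0(X,E)\oplus U',\qquad
U'=\ker\Bigl((\phi_a-\phi'_a)_a\colon U\to\bigoplus_{a=1}^cE|_{x_a}\Bigr).
\]
Minimality of $f$ gives $\dim U=\max\{\chi(f^*E)-s_0,0\}$. The displayed linear map is general, so
\[
\dim U'=\max\{\chi''-s_0,0\}.
\]

For $m\le m_1$, let $D$ consist of smooth points of $C''$ corresponding to $w_1,\dots,w_m$. The points $y_b$ are general. So the map $H^0(X,E)\to\bigoplus_{b\le m}E|_{y_b}$ has kernel of dimension $s_m$ and cokernel of dimension $\gamma=mr-s_0+s_m\ge0$. The maps $\psi_b$ induce a general linear map from $U'$ to this cokernel. Therefore
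\[
h^0(f''^*E(-D))=s_m+\max\{\dim U'-\gamma,0\}=\max\{\chi''-mr,\ s_m\}.
\]
This is zero for $m=m_1$, which also settles all larger $m$. Thus $f''$ satisfies (G2).

\medskip\noindent\emph{Conclusion.}
The Brill--Noether number of $f''$ is nonnegative. Indeed, it is at least $\rho(g,d)\ge0$ if $j<k$, and it equals $\rho(g,d)-cN$ if $j=k$. So $T$-minimality with $m=0$ gives (G1). Conditions (G3) and (G4) hold because $C$ is a component of $C''$, and every other component is contracted or belongs to $M$. Hence $f''$ is good. Lemma~\ref{lem:move} now gives the result for every $q\ge q_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat one residue class of $d\in\Gamma$ modulo $\delta$. All pairs below have $d$ in this class. The values of each $e_j$ then form a coset of $\ZZ$. Two pairs with the same value of $e_j$ differ by an integer multiple of $(j,\delta)$.

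\medskip\noindent\emph{Claim 1. Let $0\le j\le k$, and let $e$ be a value of $e_j$. Assume $e\le0$ if $j=0$, and $Ne\ge h^0(X,T)$ if $j=k$. Then all pairs with $e_j=e$ and $d$ sufficiently large are good.}

We use induction on $j$. The case $j=0$ is Proposition~\ref{prop:fixed}. For $j\ge1$, apply the induction hypothesis to a value $e'\le-1$ of $e_{j-1}$. This gives good pairs with $g\ge2$, $e_{j-1}=e'$ and $d$ arbitrarily large. For these pairs $e_j=e'+d/\delta$, so we can choose one with $e_j\ge\max\{e,A\}$. It is $j$-adapted.

Apply Proposition~\ref{prop:lower} with $c=e_j-e$. When $j=k$, its hypothesis holds because $\rho-cN=Ne-h^0(X,T)\ge0$. This proves Claim 1.

\medskip\noindent\emph{Claim 2. There is $B>0$ such that a pair is good whenever $e_j\le-B$ and $e_{j+1}\ge B$ for some $0\le j<k$.}

By Claim 1 there is a good pair $(g_j,d_j)$ with $g_j\ge2$, $e_j\le0$ and $e_{j+1}\ge A$. Any pair satisfying these inequalities is both $j$-adapted and $(j+1)$-adapted. The inequalities are preserved by adding $(j,\delta)$ or $(j+1,\delta)$. By Lemma~\ref{lem:move}, the pair
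\[
(g_j,d_j)+\alpha(j,\delta)+\beta(j+1,\delta)
\]
is good for all integers $\alpha,\beta\ge0$. Every pair $(g,d)$ in our residue class has this form, with the integers
\[
\alpha=e_{j+1}(g,d)-e_{j+1}(g_j,d_j),\qquad \beta=e_j(g_j,d_j)-e_j(g,d).
\]
This proves Claim 2.

\medskip
Now let $g\ge1$ and $\rho(g,d)\ge0$. Then $d\ge0$ and $e_0\le0\le e_k$. If $|e_j|\ge B$ for all $0\le j\le k$, the pair is good by Claim 2. Otherwise it lies on one of finitely many lines $e_j=e$ covered by Claim 1. Each of these lines contains only finitely many pairs with $d\ge0$ that are not good. The theorem follows from Lemma~\ref{lem:smooth}.
\end{proof}

\section{Applications and sharpness}

\begin{proof}[Proof of Corollary~\ref{cor:interp}]
Write $s_m=s_m(T)$ and $\chi=\chi(f^*T)$. By definition,
\begin{equation}\label{eq:cm}
\chi-mN\ge s_m\quad\Longleftrightarrow\quad\rho\ge c_m.
\end{equation}

(1) Interpolation means that $\chi\ge0$ and $h^0(f^*T(-D))=\max\{\chi-mN,0\}$ for general $D$ of every degree $m$. For nondegenerate $f$, this forces $\rho\ge c(X)$, by \eqref{eq:lower} and \eqref{eq:cm}. Conversely, if $\rho\ge c(X)$, then $T$-minimality implies interpolation, and Theorem~\ref{thm:main} applies.

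(2) Suppose $\rho\ge c_m$. Since $c_m\ge0$, Theorem~\ref{thm:main} applies. By \eqref{eq:cm}, its map satisfies $H^1(f^*T(-p_1-\dots-p_m))=0$. So evaluation is smooth at $f$, and therefore dominant.

Conversely, suppose that evaluation is dominant on the smooth scheme of nondegenerate unobstructed maps of degree $d$. By generic smoothness its differential is surjective at some $f$. Then $\chi-mN=h^0(f^*T(-p_1-\dots-p_m))\ge s_m$, so $\rho\ge c_m$.

It remains to compute $c(X)$. The case $H^0(X,T)=0$ is immediate.

\medskip\noindent\emph{Grassmannians.}
Consider $m$ general $a$-dimensional subspaces of $\CC^n$. We show by induction on $n$ that $s_mc_m=0$ unless $m=4$ and $n=2a$. By duality we may assume $2a\le n$. There are three cases.

Suppose $(m-1)a\le n$. The first $m-1$ subspaces, together with a complement, give a direct sum decomposition of $\CC^n$. The last subspace projects with maximal rank to each summand. The block diagonal group is transitive on such subspaces, so $c_m=0$.

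Suppose $a<ma-n<n$. Up to $GL_n$, a general configuration is given by the kernel of a surjection $(\CC^a)^m\to\CC^n$, modulo $GL_a^m$. Passing to the annihilator of the kernel (Gale duality) replaces $n$ by $n'=ma-n$ and preserves $s_m$ and $c_m$. The case $(m,n')=(4,2a)$ cannot arise, since it would give $n=n'$. So induction applies.

Otherwise $ma\ge2n\ge4a$. Then either $m=4$ and $n=2a$, or $m\ge5$. In the latter case, the dimension vector $(n;a,\dots,a)$ lies in the fundamental region of the $m$-subspace quiver, which is wild. By Kac's theorem \cite{Ka}, a general representation with such a dimension vector has only scalar endomorphisms. So $s_m=0$.

If $m=4$ and $n=2a$, the first three subspaces have stabilizer $PGL_a$. The fourth is the graph of a general $a\times a$ matrix, on which $PGL_a$ acts by conjugation. So $s_4=a-1$ and $c_4=a$.

\medskip\noindent\emph{Quadrics.}
We have $c_m=0$ for $m\le2$. Let $m\ge3$. Suppose that an element of $\mathfrak{so}_{N+2}$ has $m$ general isotropic vectors as eigenvectors, with eigenvalues $\lambda_i$. These vectors are pairwise nonorthogonal, so $\lambda_i+\lambda_{i'}=0$ for $i\ne i'$. Hence all $\lambda_i$ vanish. It follows that $s_m=0$ for $m>N$, and that
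\[
s_m=\binom{N+2-m}{2},\qquad c_m=\frac{m(m-3)}2\qquad(3\le m\le N).
\]
Thus $c(X)=N(N-3)/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BN}]
Let $X=G(a,n)$, with tautological sequence $0\to S\to\OO^n\to Q\to0$. Then $T=S^\vee\otimes Q$. A map of Pl\"ucker degree $e$ has $d=ne$, and
\[
\rho=ne-a(n-a)(g-1)-(n^2-1)=a^2(g-1)+1-n\bigl(n-e+a(g-1)\bigr).
\]
Take $f$ from Theorem~\ref{thm:main}. Put $F=f^*S^\vee$ and $V=(\CC^n)^\vee$, so that
\[
0\to f^*Q^\vee\to V\otimes\OO_C\to F\to0.
\]
The map $V\to H^0(F)$ is injective. Indeed, a nonzero $\lambda$ in its kernel would give a nonzero vector field $v\otimes\lambda$ vanishing along $f$, for any nonzero $v\in\CC^n$.

Since $F\otimes f^*Q$ is stable, both factors are stable. The kernel of the Petri map is $H^0(f^*Q^\vee\otimes F^\vee\otimes\omega_C)=H^1(f^*T)^\vee=0$.
\end{proof}

\begin{rem}\label{rem:sharp}
The numerical restrictions in Theorem~\ref{thm:main} cannot be removed.
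\begin{enumerate}
\item The inequality $\rho\ge0$ holds for every nondegenerate unobstructed map.
\item The exceptional set can be nonempty. Let $X\subset\PP^{N+1}$ be a quadric with $N\ge4$. A genus one map of projective degree $N$ has $\rho=N^2-\binom{N+2}2\ge0$. Its image spans at most a $\PP^{N-1}$, so it is orthogonal to two independent vectors $v,w$. The vector field $v\wedge w\in\mathfrak{so}_{N+2}$ vanishes along it. So no such map is $T$-minimal.
\item In genus zero there can be infinitely many exceptions. On a rational curve of odd Pl\"ucker degree in $G(2,4)$, each of $S^\vee$ and $Q$ splits into line bundles of different degrees. Their tensor product has two summands whose degrees differ by at least two. So it does not satisfy interpolation, and in large degree the map is not $T$-minimal.
\end{enumerate}
\end{rem}

\end{document}
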